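\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cw}{\mathfrak{c}}
\newcommand{\Ex}{\mathsf{E}}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
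\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cs}{cs}

\begin{document}

\title[$G_2$-Instantons over Twisted Connected Sums]{Counting $G_2$-Instantons over Twisted Connected Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine entire moduli spaces of non-flat $G_2$-instantons over compact manifolds with holonomy $G_2$. The manifolds are twisted connected sums of two Fano threefolds of Picard rank one, and the bundles are $SO(3)$-bundles with $w_2\neq0$ of least charge on the $K3$ fibre. When the circles are short and the neck is long, we prove that the moduli space is compact and that every instanton is close to a matching pair of stable bundles on the Fano threefolds. These bundles form two Lagrangians in the moduli space of instantons on $K3$. If the Lagrangians are transverse, the $G_2$-instanton moduli space is their intersection. For nine pairs of Fano families it is exactly one regular point.
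\end{abstract}

\maketitle

\section{\large\bf Introduction}

\subsection{\em Background}\hfill

\vspace{2mm}

Donaldson--Thomas \cite{DT98} and Donaldson--Segal \cite{DS11} proposed to count $G_2$-instantons in the way that the Casson invariant counts flat connections in dimension three. A count requires knowledge of the whole moduli space, and the general compactness theory \cite{N88,T00} allows both bubbling and singular limits. Ma \cite{M23} showed that neither occurs on projectively flat bundles over $G_2$-orbifolds, where the energy vanishes. He defined and computed a count in that setting, as a first step towards a complete description of moduli spaces over manifolds with holonomy $G_2$. The model for such a description is Kronheimer's work on Kummer surfaces \cite{K91}.

For non-flat bundles over compact manifolds with holonomy $G_2$, the literature provides constructions. See \cite{W13,P22,G25} for resolved orbifolds and \cite{SW15,W16,MNS21} for twisted connected sums. These produce some points of a moduli space, but do not say whether there are others, or whether the moduli space is compact. Complete descriptions have been given in reduced holonomy, for instance by Y.~Wang \cite{Wa18} for products with a circle.

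For twisted connected sums there is an expected answer, which goes back to ideas of Donaldson--Thomas and Tyurin. The manifold is built from two threefolds along a $K3$ surface. Stable bundles on the threefolds define two Lagrangians in the moduli space of instantons on the $K3$ surface, as handlebodies do in a Heegaard splitting, and the $G_2$-instantons should correspond to their intersection points. S\'a Earp--Walpuski \cite{SW15} proved that each transverse intersection point gives an instanton. To count instantons one needs the converse. This paper proves the converse for bundles of least charge.

\subsection{\em Main Results}\hfill

\vspace{2mm}

Throughout, $X$ denotes a smooth Fano threefold with $\Pic X=\Z H$ and $(-K_X)^3\geq10$. Write $-K_X=\iota H$ and $n=\iota H^3$. There are twelve families \cite{IP99}:
\[
\begin{array}{c|cccc}
X&\PP^3&\text{quadric }Q&V_d\ (2\le d\le5)&X_n\ (n=10,12,14,16,18,22)\\ \hline
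(\iota,n)&(4,4)&(3,6)&(2,2d)&(1,n)
\end{array}
\]
In each case $-K_X$ is very ample, $\iota^2n\geq10$ and $n\geq4$. A smooth $S\in|-K_X|$ is a $K3$ surface, and $h=H|_S$ is a primitive class with $h^2=n$.

\begin{dfn}
An even matching of two such pairs $(X_\pm,S_\pm)$ is a hyperk\"ahler $K3$ surface $(\Sigma,\omega_1,\omega_2,\omega_3)$ with $\int\omega_j^2=1$, together with identifications of $S_+$ and $S_-$ with $\Sigma$ in the complex structures with K\"ahler forms $\omega_1$ and $\omega_2$. We require that $[\omega_1]=h_+/\sqrt{n_+}$, that $[\omega_2]=h_-/\sqrt{n_-}$, and that
\begin{equation}\label{e:W}
\{\gamma\in H^2(\Sigma;\Z):\gamma\cdot[\omega_3]=0\}=W:=\Z h_+\oplus\Z\,\tfrac12(h_++h_-).
\end{equation}
\end{dfn}

Two families contain an evenly matched pair exactly when $8$ divides $n_++n_-$. The twisted connected sum construction \cite{K03,CHNP15} then gives a compact simply connected $7$-manifold $Y$ with $H^2(Y;\Z/2)=\Z/2$. It carries torsion-free $G_2$-structures $\phi_T$ with holonomy $G_2$ and a neck close to $[0,2T]\times\TT^2\times\Sigma$. The two circles of $\TT^2$ have radius $\ell$, which is a free parameter.

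Let $\kappa_0\in\{\frac32,2\}$ be determined by $\kappa_0\equiv-n_\pm/4$ modulo $1$. This is the least charge $-p_1/4$ of an $SO(3)$-instanton on $\Sigma$ with $w_2=h_\pm$. Let $M$ be the moduli space of these instantons. It is a point if $\kappa_0=\frac32$ and a $K3$ surface if $\kappa_0=2$. Let $\LL_\pm$ be the moduli space of stable rank two sheaves on $X_\pm$ with
\[
c_1=H_\pm,\qquad (c_2-\tfrac14c_1^2)\cdot(-K_{X_\pm})=\kappa_0,\qquad c_3=0 .
\]
Restriction embeds $\LL_\pm$ in $M$ as compact Lagrangian submanifolds, possibly empty (Proposition~\ref{p:lag}). The classes in $H^4(X_\pm;\R)$ of anticanonical degree one glue to a class $[u]\in H^4(Y;\R)$. We consider all $G_2$-instantons with the corresponding characteristic classes:
\[
\M_T:=\left\{(P,A):\begin{array}{l}P\to Y\text{ an $SO(3)$-bundle},\ w_2(P)\neq0,\ p_1(P)=-4\kappa_0[u],\\ A\text{ a connection on $P$ with }F_A\wedge\star\phi_T=0\end{array}\right\}\Big/\cong .
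\]
An instanton is called regular if its deformation operator $L_A$ is invertible.

\begin{thm}\label{t:main}
For every sufficiently small $\ell>0$ there is $T_0$ such that the following hold.
\begin{enumerate}
\item $\M_T$ is compact in the $C^\infty$ topology for $T\geq T_0$. Every sequence $A_i\in\M_{T_i}$ with $T_i\to\infty$ has a subsequence that converges, without bubbling or singularities, to the pair of Hermitian--Yang--Mills connections determined by a point of $\LL_+\cap\LL_-$.
\item If $\LL_+$ and $\LL_-$ are transverse, then for $T\geq T_0$ every point of $\M_T$ is regular, and gluing is a bijection
\[
\LL_+\cap\LL_-\longrightarrow\M_T .
\]
\end{enumerate}
\end{thm}

We are not aware of a published determination of a non-empty moduli space of non-flat $G_2$-instantons over a compact manifold with holonomy $G_2$. Theorem~\ref{t:main} gives explicit ones.

\begin{cor}\label{c:one}
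Let $X_+$ be of type $Q$, $X_{14}$ or $X_{22}$, and let $X_-$ be of type $V_5$, $X_{10}$ or $X_{18}$. For every even matching, small $\ell$ and large $T$, the space $\M_T$ consists of exactly one point, and this point is regular.
\end{cor}

\begin{cor}\label{c:V4}
Let $X_\pm$ be intersections of two quadrics in $\PP^5$, and fix $\Sigma$. Then $M$ is a double plane in each of its two complex structures, and $\LL_\pm$ are the preimages of the lines given by the pencils of quadrics through $X_\pm$. For almost every pair of pencils, small $\ell$ and large $T$, the space $\M_T$ is regular and in bijection with the intersection of these two curves of genus two. This intersection is non-empty for a non-empty open set of pairs.
\end{cor}

We explain the main difficulty. The topology of $P$ fixes the total charge, but not how it is divided between the two halves of $Y$. Charge can cross the neck in classes $S^1\times\gamma$ with $\gamma\in H_2(\Sigma)$. If this happens, the limits on the halves need not be circle-invariant, and algebraic geometry says nothing about them. We show that the charge which crosses is quantized, and that it is bounded by the charge stored in the cores of the halves. The two facts conflict once there is an effective estimate for the Ricci-flat metrics on the halves. We prove such an estimate, a Schwarz lemma, when $\ell$ is small. The limits are then reflexive sheaves, and a Bogomolov inequality leaves no energy for bubbling.

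We do not treat higher charge, where $M$ is not compact. Nor do we prove invariance of the count under deformations that leave this region of the space of $G_2$-structures.

\subsection{\em Outline}\hfill

\vspace{2mm}

Section~\ref{s:prelim} fixes the geometry. Section~\ref{s:bundles} contains the algebraic geometry, and Section~\ref{s:schwarz} the Schwarz lemma. Compactness is proved in Section~\ref{s:compact}. In Section~\ref{s:count} we finish the proof of Theorem~\ref{t:main} and calculate the examples.

\section{\large\bf Preliminaries}\label{s:prelim}

\subsection{\em Twisted Connected Sums}\hfill

\vspace{2mm}

We first recall why even matchings exist. The lattice $W$ is even exactly when $8\mid n_++n_-$, and it then embeds primitively in the $K3$ lattice. A very general unit vector $[\omega_3]\in W^\perp\otimes\R$ satisfies \eqref{e:W}. The periods $[\omega_2]+i[\omega_3]$ and $[\omega_1]-i[\omega_3]$ fill maximal totally real submanifolds of the period domains of polarized $K3$ surfaces of degrees $n_+$ and $n_-$. The general polarized $K3$ surface of degree $n_\pm$ is anticanonical in a member of the given Fano family \cite{B04}. So a very general $[\omega_3]$ gives a matching, as in \cite[\S6]{CHNP15}. Note that \eqref{e:W} implies $\Pic S_\pm=\Z h_\pm$.

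We describe the $+$ half and drop the subscript. Choose a second smooth member of $|-K_X|$ meeting $S$ transversely in a curve $\Gamma$, and let $\pi:Z\to X$ be the blow-up along $\Gamma$. The pencil defines $f:Z\to\PP^1$ with $f^{-1}(\infty)=S$. The exceptional divisor is $D=\Gamma\times\PP^1$, and
\begin{equation}\label{e:D}
[D]=\iota H-[S].
\end{equation}
The group $H^3(Z;\Z)$ is torsion-free, and $V=Z\setminus S$ is simply connected with $H^2(V;\Z)=\Z H$ \cite{CHNP15}. Rescale $f$ so that it is a submersion over $|f|\geq1$, and fix a smooth trivialization there. Write
\[
f=e^{t+i\theta},\qquad s=\ell t,\qquad\beta=\ell\theta,\qquad k=H/\sqrt n .
\]
By \cite[Theorems D and E]{HHN15}, there is a unique Calabi--Yau structure $(\omega,\Omega)$ on $V$ with $[\omega]=k|_V$ that is exponentially asymptotic to
\[
\omega_1+ds\wedge d\beta,\qquad(d\beta-i\,ds)\wedge(\omega_2+i\omega_3).
\]
The form $\Omega/\ell$ is independent of $\ell$ and has a simple pole along $S$. Let $\alpha$ be arc length on another circle of radius $\ell$. Then $Y_+=S^1\times V$ carries $\phi_+=d\alpha\wedge\omega+\Rea\Omega$, which is asymptotic to
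\[
\phi_\infty=\nu+\vartheta,\qquad\nu=d\alpha\wedge ds\wedge d\beta,\qquad\vartheta=d\alpha\wedge\omega_1+d\beta\wedge\omega_2+ds\wedge\omega_3 .
\]
The half $Y_-$ is defined in the same way from the triple $(\omega_2,\omega_1,-\omega_3)$. We write $V^{\le R}$ and $Y_\pm^{\le R}$ for the regions $s_\pm\le R$.

The manifold $Y$ is obtained by identifying the regions $0\le s_\pm\le2T$ through $s_-=2T-s$, $\alpha_-=\beta$, $\beta_-=\alpha$. This region is the neck $[0,2T]\times N$, where $N=\TT^2\times\Sigma$. Put $\tau(s)=\min(s,2T-s)$. For fixed $\ell$ there is $\delta>0$ such that, with all derivatives,
\begin{equation}\label{e:phi}
\phi_T-\phi_\infty=O(e^{-\delta\tau})\ \text{on the neck},\qquad\phi_T-\phi_\pm=O(e^{-\delta T})\ \text{on }Y_\pm^{\le3T/2};
\end{equation}
see \cite[\S5]{K03} and \cite[\S3]{CHNP15}. By Mayer--Vietoris, $H^2(Y;\Z/2)=\Z/2$, and the generator restricts to $H_\pm$ on $Y_\pm$.

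Let $u$ be a closed $4$-form on $Z$ that equals $\omega_1^2$ on $t\geq0$ and represents the pull-back of the class in $H^4(X;\R)$ of anticanonical degree one. Thus $u\cdot[S]=1$ and $u\cdot H=1/\iota$. Since $\omega_1^2=\omega_2^2$, the forms on the two halves define a closed form $u$ on $Y$. Its class is independent of the choices, because $H^3(\Sigma)=0$.

\subsection{\em Linear Algebra}\hfill

\vspace{2mm}

Normalize the inner product on $\mathfrak{so}(3)$ so that $\cw(A):=-\langle F_A\wedge F_A\rangle$ represents $-p_1/4$. A $G_2$-instanton satisfies $\cw(A)\wedge\phi=|F_A|^2\vol$. The first identity below underlies the dimension reduction in \cite{Wa18}.

\begin{lem}\label{l:linear}
Suppose that $F_A\wedge\star\phi_+=0$ at a point of $Y_+$. Let $\mu$ be a multiple of $ds\wedge d\beta$ with $0\le\mu\le\omega$. Then
\begin{enumerate}
\item $\cw(A)\wedge\Rea\Omega=2\,|\partial_\alpha\lrcorner F_A|^2\vol$;
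\item $\cw(A)\wedge\Ima\Omega=0$;
\item $\cw(A)\wedge\big(d\alpha\wedge(\omega-\mu)+\frac14\Rea\Omega\big)\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
It suffices to treat a real $2$-form $F$. Write $F=F_8+F_6+d\alpha\wedge b$, with $F_8$ primitive of type $(1,1)$ and $F_6$ of type $(2,0)+(0,2)$. The equation says that $F_6+d\alpha\wedge b=v\lrcorner\Rea\Omega+2\,d\alpha\wedge(v\lrcorner\omega)$ for some $v\in TV$. Hence $|b|^2=2|F_6|^2$. We have $-F\wedge F\wedge d\alpha\wedge\omega=(|F_8|^2-|F_6|^2)\vol$, and subtracting this from $|F|^2\vol$ gives (1). For (2), contract $F\wedge\star\phi_+=0$ with $\partial_\alpha$ and wedge with $F$, using $\partial_\alpha\lrcorner\star\phi_+=-\Ima\Omega$.

For (3), consider $-F\wedge F\wedge d\alpha\wedge(\omega-\mu)$. Mixed terms vanish for type reasons. The form $F_6$ contributes at least $-|F_6|^2=-\frac12|b|^2$, since $\mu\geq0$. The form $\mu$ has comass at most one, so $-F_8\wedge F_8\wedge d\alpha\wedge\mu\le|F_8|^2\vol$, and $F_8$ contributes a non-negative amount. Now apply (1).
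\end{proof}

\subsection{\em Instantons on the $K3$ Surface}\hfill

\vspace{2mm}

\begin{lem}\label{l:K3}
Every ASD $SO(3)$-connection on $\Sigma$ with $w_2=h_+$ has holonomy $SO(3)$ and charge at least $\kappa_0$. If $B_i$ are connections of charge $\kappa_0$ with this $w_2$ and $\|F^+_{B_i}\|_{L^2}\to0$, then along a subsequence the measures $|F_{B_i}|^2$ converge to $|F_B|^2$ for some $B\in M$. The space $M$ is a compact manifold, and $T_BM=\ker(d_B^*\oplus d_B^+)$.
\end{lem}

\begin{proof}
Since $\Sigma$ is simply connected, a connection with smaller holonomy comes from a line bundle whose class is anti-self-dual and congruent to $h_+$ modulo $2$. By \eqref{e:W}, the only integral anti-self-dual class is $0$, so this is impossible. Irreducible instantons on a hyperk\"ahler surface are unobstructed, and those of charge $\kappa$ form a manifold of dimension $8\kappa-12$. So $\kappa\geq\frac32$. Also $\kappa\equiv-n_+/4$ modulo $1$, so $\kappa\geq\kappa_0$.

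By Sedlacek's theorem \cite{S82}, a subsequence of $B_i$ converges weakly away from finitely many points to an ASD connection with the same $w_2$ and charge at most $\kappa_0$. By the first part no energy is lost. This proves the second claim, and with Uhlenbeck compactness the third.
\end{proof}

In particular, points of $M$ have no non-trivial automorphisms. By Donaldson's theorem \cite{DK90}, $M$ is also the moduli space of stable rank two bundles on $S_\pm$ with $c_1=h_\pm$ and $c_2-c_1^2/4=\kappa_0$.

\section{\large\bf Stable Bundles on the Halves}\label{s:bundles}

For a rank two sheaf put $\kappa(\cdot)=c_2-c_1^2/4$. Stability means slope stability. We use standard facts from \cite{HL10}. In particular, a stable rank two bundle $G$ on any $K3$ surface has $8-4\kappa(G)=\chi(G,G)\le2$, so $\kappa(G)\geq\frac32$.

\subsection{\em The Lagrangians}\hfill

\vspace{2mm}

The first lemma is a variant of Bogomolov's restriction argument.

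\begin{lem}\label{l:restrict}
Let $S'\in|-K_X|$ be smooth with $\Pic S'=\Z h$. Let $E$ be a stable rank two bundle on $S'$ with $c_1=h$ and $\kappa(E)\le2$.
\begin{enumerate}
\item The restriction of $E$ to every smooth curve in $|\iota h|$ is stable.
\item $H^1(S',\End E\otimes\cO(-jh))=0$ for all $j\geq\iota$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Otherwise the restriction has a quotient line bundle of degree at most $\iota n/2$. The kernel $E'$ of the map from $E$ to this quotient has $c_1(E')=(1-\iota)h$ and $\kappa(E')\le2-\iota^2n/4<0$. By Bogomolov's inequality there is a saturated subsheaf $\cO(ah)\subset E'$ with $m:=2a+\iota-1>0$, and then $\kappa(E')\geq-m^2n/4$. Stability of $E$ gives $a\le0$, so $0<m\le\iota-1$. Hence $\iota\geq2$ and $2\geq(2\iota-1)n/4\geq3$, which is absurd.

(2) Let $0\to E(-jh)\to G\to E\to0$ be a non-split extension. Measure slopes in units of $h^2$, so that $G$ has slope $\bar\mu=(1-j)/2$. Suppose the maximal destabilizing subsheaf of $G$ has slope at least $\frac12$. By stability of $E$ and $E(-jh)$, it then maps isomorphically to $E$ and splits the sequence. With the dual argument, this shows that all Harder--Narasimhan slopes $\mu_i$ of $G$ lie strictly between $\frac12-j$ and $\frac12$. Factors of rank $1$, $2$ or $4$ therefore have $|\mu_i-\bar\mu|\le(j-1)/2$. So does a factor of rank $3$, whose deviation is a third of that of the other factor.

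The quantity $c_1^2/\mathrm{rank}-2\,\mathrm{ch}_2$ is non-negative on each factor. Computing it for $G$ in two ways gives
\[
4\kappa(E)-nj^2\geq-n\sum_ir_i(\mu_i-\bar\mu)^2\geq-n(j-1)^2,
\]
where $r_i$ are the ranks. Thus $n(2j-1)\le8$. But $n(2\iota-1)\geq10$ in every family.
\end{proof}

\begin{lem}\label{l:fano}
Let $\cF$ be a stable reflexive rank two sheaf on $X$ with $c_1=H$ and $\kappa(\cF)\cdot(-K_X)\le\kappa_0$. Then equality holds, $\cF$ is locally free, and $\cF|_S$ is stable.
\end{lem}

\begin{proof}
A very general $S'\in|-K_X|$ has Picard group $\Z h$, because $S$ does, and avoids the finitely many singular points of $\cF$. Since the rank of $\cF$ is less than $\dim X$, Maruyama's theorem \cite{Mar80} shows that $\cF|_{S'}$ is semistable. It is stable because $c_1=h$. Its charge is at least $\frac32$ and congruent to $\kappa_0$ modulo $1$, so it equals $\kappa_0$.

Let $S''\in|-K_X|$ be smooth and transverse to $S'$. The torsion-free sheaf $\cF|_{S''}$ is stable, because its restriction to the ample curve $S'\cap S''$ is stable by Lemma~\ref{l:restrict}. Its double dual has charge at least $\frac32>\kappa_0-1$, so $\cF|_{S''}$ is locally free. We may take $S''$ through any given singular point of $\cF$, so there is none. We may also take $S''=S$.
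\end{proof}

\begin{prop}\label{p:lag}
Every sheaf $\cF\in\LL$ is locally free and satisfies $H^1(X,\End_0\cF(-S))=0$. Restriction to $S$ embeds $\LL$ in $M$ as a compact complex Lagrangian submanifold with tangent space $H^1(X,\End_0\cF)$.
\end{prop}

\begin{proof}
By Lemma~\ref{l:fano}, $\cF^{**}$ is locally free with the same $c_2$ as $\cF$. Both sheaves have $c_3=0$, so they coincide. The space $\LL$ is projective, since semistability and stability agree for $c_1=H$.

Suppose $\cF,\cF'\in\LL$ have isomorphic restrictions to $S$. The group $H^1(X,\Hom(\cF,\cF')(-mS))$ vanishes for large $m$. By Lemma~\ref{l:restrict}(2) and descending induction, it vanishes for all $m\geq1$. So the isomorphism extends to a map $\cF\to\cF'$ with non-zero determinant, which is an isomorphism. Taking $\cF'=\cF$ shows that restriction is injective on $H^1(\End_0\cF)$, and by Serre duality that $H^2(\End_0\cF)=0$. Hence $\LL$ is smooth and embedded. Tyurin's duality argument shows that it is Lagrangian; see \cite[\S1]{SW15}.
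\end{proof}

\subsection{\em Sheaves on the Blow-up}\hfill

\vspace{2mm}

\begin{prop}\label{p:block}
Let $\cE$ be a reflexive rank two sheaf on $Z$ that is locally free near $S$, with $\cE|_S\in M$. Then
\[
(\kappa(\cE)-\kappa_0u)\cdot k\geq0 .
\]
If equality holds, then $\cE\cong\pi^*\cF\otimes\cO(aS)$ for some $\cF\in\LL$ and $a\in\Z$.
\end{prop}

\begin{proof}
By \eqref{e:D}, the left side equals $\kappa(\cE|_D)/(\iota\sqrt n)$. The sheaf $\cE|_D$ is torsion-free, and we let $G$ be its double dual. By Lemma~\ref{l:restrict}, $G$ is stable on $\Gamma\times\{\infty\}$. Fix an ample class $\xi$ on $D$. Every saturated line bundle $L\subset G$ satisfies $(2L-c_1(G))\cdot[\Gamma\times\{\infty\}]\le-1$, while $(2L-c_1(G))\cdot\xi$ is bounded above. So $G$ is stable for $\xi+m[\Gamma\times\{\infty\}]$ when $m$ is large. Bogomolov's inequality gives $\kappa(\cE|_D)\geq\kappa(G)\geq0$.

In the case of equality, $\cE|_D=G$, and $G$ is projectively flat by Donaldson's theorem. So $\cE$ is locally free near $D$, and is $\cO(a)^{\oplus2}$ on every fibre of $D\to\Gamma$. Therefore $\cE(-aS)=\pi^*\cF$ for a reflexive sheaf $\cF$ on $X$. This sheaf is stable because $\cF|_S$ is, and Lemma~\ref{l:fano} shows that $\cF\in\LL$.
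\end{proof}

Let $\cF\in\LL$, and let $B\in M$ be its restriction. By \cite{SE15} and \cite[Theorem 1.1]{JW18}, $\pi^*\cF|_V$ has a projectively Hermitian--Yang--Mills metric exponentially asymptotic to that of $\cF|_S$. We write $A_\cF$ for the induced $SO(3)$-connection, and also for its pull-back to $S^1\times V$, which is a $G_2$-instanton.

This connection is unique among those whose metric on $\End_0\pi^*\cF$ is uniformly equivalent to a smooth metric over $Z$. Indeed, given two, the identity is a bounded holomorphic section of a Hermitian--Yang--Mills bundle of slope zero. Its squared norm is bounded and subharmonic on the asymptotically cylindrical manifold $V$, hence constant. So the identity is parallel, and the two irreducible connections coincide.

\section{\large\bf A Schwarz Lemma for Short Circles}\label{s:schwarz}

The result of this section says that, for small $\ell$, the metric $\omega$ dominates an asymptotically flat metric on the base of $f$, with a remainder whose class is close to the nef class $k$. It is suggested by the geometry of the degenerations in \cite{SZ19}, whose results we do not use.

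\begin{prop}\label{p:schwarz}
If $\ell$ is sufficiently small, there is a smooth function $m:\R\to[0,1]$, vanishing for $s\le0$ and tending exponentially to $1$, such that
\[
\eta:=\omega-m(s)\,ds\wedge d\beta\geq0\qquad\text{and}\qquad\int_Vu\wedge\eta<\frac38 .
\]
\end{prop}

Fix a small $\epsilon>0$. In this section $\ell$ is small in terms of $\epsilon$, and the constants $c,C$ depend on $\epsilon$ but not on $\ell$. We normalize $dd^c$ by $dd^cg(t)=g''\,dt\wedge d\theta$.

\subsection{\em The Reference Metric}\hfill

\vspace{2mm}

The class $k+\epsilon[S]$ is K\"ahler, because $Z\subset X\times\PP^1$. It contains a K\"ahler form $\omega_Z$ with $\omega_Z|_S=\omega_1$ \cite[Proposition 2.1]{CGZ13}. Put $s_0=\epsilon/\ell$ and
\[
\hat\omega=\omega_Z+\rho\,ds\wedge d\beta,\qquad
\rho=\begin{cases}0&t\le0,\\2&t\geq1\text{ and }s\le s_0,\\ \epsilon&s_0+1\le s\le s_1,\\1&s\geq s_1+1.\end{cases}
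\]
The function $\rho$ is interpolated by fixed monotone profiles, in the variable $t$ on the first gap and in $s$ on the other two. The volume form $\omega^3$ is $\ell^2$ times a fixed form, and it equals $3(1+O(e^{-t}))\,\omega_1^2\wedge ds\wedge d\beta$ on the end. We choose $s_1$ so that $\int_V(\omega^3-\hat\omega^3)=0$, that is,
\[
6\pi\ell\int_0^\infty(1-\rho)\,ds+O(\ell^2)=(k+\epsilon[S])^3 .
\]
Hence $s_0+1<s_1\le C_0/\ell$, with $C_0$ independent of $\epsilon$. By \cite[Theorems 4.1 and E]{HHN15},
\[
\omega=\hat\omega+dd^c\varphi
\]
for an exponentially decaying function $\varphi$. Put $\lambda=\log(\omega^3/\hat\omega^3)$. We record three properties of $\hat\omega$.

(a) On $U=\{s\geq s_0/2\}$ we have $t\geq\epsilon/2\ell^2$, so $e^{-t/2}$ absorbs any fixed negative power of $\ell$. There $\hat\omega$ differs from $\omega_1+\rho\,ds\wedge d\beta$ by $O(e^{-t/2})$ in $C^2$, and $\lambda=-\log\rho+O(e^{-t/2})$. The universal cover of $U$ has holomorphic charts of uniform size in which $\hat\omega$ is uniformly equivalent to the Euclidean metric. They are given by $s+i\beta$ and holomorphic fibre coordinates on $Z$ near $S$. Local estimates are always made in these charts.

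(b) We have $\lambda<0$ on $\{s\le s_0\}$. On a fixed compact set this holds because $\omega^3=O(\ell^2)$. Outside a large compact set it holds because $\rho=2$.

(c) The bisectional curvature of $\hat\omega$ is at most $C$. On $t\le1$, the form $\hat\omega$ is a small perturbation of $\omega_Z$. Where $\rho=2$, it is induced by a holomorphic embedding in the product of $(Z,\omega_Z)$ and a flat cylinder, and the Gauss equation applies. On $U$ we use (a).

\subsection{\em The Estimates}\hfill

\vspace{2mm}

\begin{lem}\label{l:C0}
There is $s_2\le s_1+C$ such that $\varphi\le\inf_V\varphi+C$ on $\{s\geq s_2\}$.
\end{lem}

\begin{proof}
\emph{Step 1: an approximate minimum.} Let $p$ minimize $\varphi$ on $V^{\le s_1+1}$. At an interior local minimum $\omega\geq\hat\omega$, so (b) gives $s_0\le s(p)\le s_1+1$. On $s\geq s_1+1$, property (a) gives $(\hat\omega+dd^ce^{-t/4})^3>\omega^3$. So for $\sigma>0$ the proper function $\varphi-e^{-t/4}+\sigma t$ attains its minimum over this region on the boundary. Letting $\sigma\to0$, we obtain
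\[
\inf_V\varphi\geq\varphi(p)-e^{-\epsilon/4\ell^2}.
\]

\emph{Step 2: a sublevel set of definite measure.} We follow B{\l}ocki \cite{Bl05}. Take a unit coordinate ball centred at $p$ on which $\hat\omega\geq a\,dd^c|x|^2$, with $a>0$ uniform, and put $v=\varphi+a|x|^2$. By Step 1, $v\geq v(0)+a/2$ on the boundary. Let $K$ be the set where $v$ has a supporting affine function from below of slope less than $a/4$. The Alexandrov--Bakelman--Pucci inequality gives $\int_K\det D^2v\geq c$. On $K$ we have $D^2v\geq0$ and $0\le dd^cv\le\omega$, so
\[
\det D^2v\le C(\det v_{j\bar k})^2\le C .
\]
Thus $K$ has measure at least $c$, and $\varphi\le\varphi(p)+C$ on $K$.

\emph{Step 3: oscillation on level sets.} Put $q(z)=\int_{f^{-1}(z)}\varphi\,\omega_Z^2$, and let $\bar q(s)$ be the mean of $q$ over the circle at level $s$. On each fibre $\varphi$ is $\omega_Z$-plurisubharmonic, so Green's formula gives $\int_{f^{-1}(z)}|\varphi-q(z)|\le C$ for $|z|\geq1$. Since $dd^c\varphi\wedge\omega_Z$ has zero integral over the fibres, the arithmetic-geometric mean inequality gives
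\begin{equation}\label{e:ddq}
dd^cq=f_*(dd^c\varphi\wedge\hat\omega^2)\geq f_*\big((e^{\lambda/3}-1)\,\hat\omega^3\big).
\end{equation}
The region $s\le s_0+1$ has $\hat\omega$-volume at most $C$, and $\lambda\geq-Ce^{-t/2}$ elsewhere. So the negative part of $dd^cq$ has mass at most $C$. The total mass is zero, hence the total variation is at most $C$.

Now $q$ is the logarithmic potential of this measure, up to a constant. On any circle centred at $0$, the function $\log|z-z'|$ differs from its mean by a function bounded in $L^1(d\theta)$, uniformly in the radius and in $z'$. We conclude that
\begin{equation}\label{e:osc}
\text{the mean of }|\varphi-\bar q(s)|\text{ over each level set }s\geq0\text{ is at most }C .
\end{equation}

\emph{Step 4: conclusion.} By Step 2 and \eqref{e:osc}, there is $s'$ with $|s'-s(p)|\le C$ and $\bar q(s')\le\varphi(p)+C$. By \eqref{e:ddq}, we have $\bar q''\geq-C$ on $U$, and $\bar q''\geq-Ce^{-t/2}$ for $s\geq s_0+1$. Also $\bar q'\to0$ at infinity. Integrating twice, and using $s'\geq s_0-C$, gives $\bar q(s)\le\bar q(s')+C$ for all $s\geq s'$. By \eqref{e:osc} and Step 1, $\varphi-\varphi(p)$ is therefore bounded in $L^1$ on each coordinate ball in $\{s\geq s'\}$. As $\varphi+C|x|^2$ is plurisubharmonic, the mean value inequality finishes the proof.
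\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:schwarz}]
The metric $\omega$ is Ricci-flat, so (c) and the Chern--Lu inequality give $\Delta_\omega\log\tr_\omega\hat\omega\geq-C_1\tr_\omega\hat\omega$. Also $\Delta_\omega\varphi=3-\tr_\omega\hat\omega$. Apply the maximum principle to $\log\tr_\omega\hat\omega-(C_1+1)\varphi$, noting that $\tr_\omega\hat\omega\to3$ at infinity. This gives
\[
\tr_\omega\hat\omega\le Ce^{(C_1+1)(\varphi-\inf\varphi)} .
\]
By Lemma~\ref{l:C0} and (a), the metrics $\omega$ and $\hat\omega$ are uniformly equivalent on $\{s\geq s_2\}$.

Let $v=|ds|^2_\omega$. Since $s$ is harmonic, $v$ is subharmonic by Bochner's formula. It tends to $1$ at infinity and is at most $C$ on $\{s\geq s_2\}$. Moreover $v\,\omega^3=3\,\omega^2\wedge ds\wedge d\beta$, and $\omega^2$ has integral one on each fibre. So the mean of $v$ over a slab between two level sets is $1+O(e^{-t})$.

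Let $\Lambda(\sigma)=\sup_{s\geq\sigma}v\geq1$. The function $\Lambda(\sigma)-v$ is non-negative and superharmonic on $\sigma\le s\le\sigma+4$. Moser's weak Harnack inequality, applied along a bounded chain of coordinate balls, bounds it below on the level $\sigma+2$ by $c$ times its mean over $\sigma+1\le s\le\sigma+3$. With the maximum principle this gives
\[
\Lambda(\sigma+2)-1\le(1-c)(\Lambda(\sigma)-1)+Ce^{-\sigma/\ell},\qquad\sigma\geq s_2 .
\]
Hence $v\le1+Ce^{-c(s-s_2)}$ on $\{s\geq s_2\}$. Let $m$ be the reciprocal of this bound, cut off on $[s_2,s_2+1]$ so that it vanishes for $s\le s_2$. Then $mv\le1$, which means $\eta\geq0$. Finally,
\[
\int_Vu\wedge\eta=u\cdot(k+\epsilon[S])+2\pi\ell\int_0^\infty(\rho-m)\,ds
\le\frac1{\iota\sqrt n}+\epsilon+2\pi\ell\,(2s_0+\epsilon s_1+C).
\]
The right side is at most $10^{-1/2}+(1+4\pi+2\pi C_0)\epsilon+C\ell$. Since $10^{-1/2}<\frac38$, it suffices to choose first $\epsilon$ and then $\ell$ small.
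\end{proof}

\section{\large\bf Compactness of Moduli Spaces}\label{s:compact}

From now on $\ell$ is fixed so that Proposition~\ref{p:schwarz} holds on both halves. Constants may depend on $\ell$, but not on $T$ or on the instanton. The rate $\delta>0$ may decrease from line to line.

\subsection{\em The Neck}\hfill

\vspace{2mm}

Let $A\in\M_T$, with curvature $F$. On the neck we use the product metric, and we write $F_\Sigma$ for the part of $F$ tangent to $\Sigma$. Define the excess by
\[
e(A)=2|F_\Sigma^+|^2+|F-F_\Sigma|^2,\qquad\Ex(a,b)=\int_{[a,b]\times N}e(A).
\]
It is comparable to $|\Pi F|^2$, where $\Pi F=F-F_\Sigma^-$. We have
\begin{equation}\label{e:excess}
|F|^2\vol=\cw(A)\wedge\nu+e(A)\vol,\qquad\int_{\{y\}\times\Sigma}\cw(A)=\kappa_0\quad\text{for }y\in[0,2T]\times\TT^2 .
\end{equation}

\begin{lem}\label{l:energy}
We have $\Ex(0,2T)\le C$. The energy of $A$ is at most $C$ outside the neck and on each piece $[s,s+1]\times N$.
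\end{lem}

\begin{proof}
The total energy is $\kappa_0\int u\wedge\phi_T=2T(2\pi\ell)^2\kappa_0+O(1)$. Choose $R$ large. By \eqref{e:phi}, on $\{\tau\geq R\}$ the energy density for $\phi_T$ is at least $1-Ce^{-\delta\tau}\geq\frac12$ times that for the product metric. By \eqref{e:excess}, this region has energy at least $2T(2\pi\ell)^2\kappa_0-C+\frac12\Ex(R,2T-R)$. Subtracting bounds $\Ex(R,2T-R)$ and the energy of the complement. The last claim follows from \eqref{e:excess}.
\end{proof}

The next two lemmas also apply, with $T=\infty$ and $\tau=s$, to instantons of finite excess and charge $\kappa_0$ on the end of $Y_\pm$ with the given $w_2$.

\begin{lem}\label{l:good}
Given $j$ and $\epsilon>0$, there are $R$ and $\epsilon'>0$ with the following property. If $\tau(s)\geq R$ and $\Ex(s-1,s+1)\le\epsilon'$, then on $[s-\frac12,s+\frac12]\times N$ the connection $A$ is, after a bundle isomorphism, $\epsilon$-close in $C^j$ to the pull-back of some $B\in M$.
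\end{lem}

\begin{proof}
Consider a sequence $A_i$ of instantons on $[-1,1]\times N$, with excess tending to zero and $G_2$-structures tending to $\phi_\infty$. After passing to a subsequence, the excess on $\{y\}\times\Sigma$ tends to zero for almost every $y$. Curvatures in $M$ are uniformly bounded. So for such $y$, Lemma~\ref{l:K3} gives
\[
\limsup_i\int_{\{y\}\times B_r(x)}|F_{A_i}|^2\le Cr^4 .
\]
The energy of a slice is $\kappa_0$ plus its excess, so these integrals are uniformly integrable in $y$. Hence the upper limit of the energy in any interior $7$-dimensional ball of radius $r$ is at most $Cr^7$. By $\epsilon$-regularity \cite{N88}, the curvatures are locally bounded, and a subsequence converges smoothly modulo gauge.

The limit has $\Pi F=0$. Parallel transport therefore identifies its restrictions to the slices with a single $B\in M$. The holonomies around $\TT^2$ are automorphisms of $B$, so they are trivial, and the limit is the pull-back of $B$.
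\end{proof}

The following is an instance of the usual Chern--Simons argument for exponential decay; compare \cite[Chapter 4]{D02}.

\begin{lem}\label{l:decay}
There are $\epsilon_1>0$ and $R_1$ with the following property. Suppose that $R\geq R_1$, and that $\Ex(s-1,s+1)\le\epsilon_1$ whenever $\tau(s)\geq R$. Then there are $B\in M$ and a temporal gauge on $\{\tau\geq R\}$ in which
\[
|\nabla^j(A-B)|\le C_{j,R}\,e^{-\delta\tau}\qquad\text{for all }j .
\]
\end{lem}

\begin{proof}
For $B\in M$, the operator $d_B^*\oplus\Pi d_B$ on $1$-forms over $N$ has injective symbol, since a decomposable anti-self-dual form is zero. We claim that its kernel is $T_BM$. Expand in Fourier series on $\TT^2$. A non-constant mode of an element of the kernel is $d_B$-exact, hence zero. In the constant mode, the $d\alpha$ and $d\beta$ components are $B$-parallel, hence zero, and what remains lies in $T_BM$.

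By Lemma~\ref{l:good}, each restriction $A(s)$ to $\{s\}\times N$ can be written as $B+a$. Here $B\in M$ depends on $s$, and $a$ is small, in Coulomb gauge, and orthogonal to $T_BM$. Absorbing the quadratic term in $\Pi F=\Pi(d_Ba+a\wedge a)$, we get
\begin{equation}\label{e:slice}
\|a\|_{L^2_{j+1}(N)}\le C_j\|\Pi F_{A(s)}\|_{L^2_j(N)} .
\end{equation}

Let $\cs(s)$ be the integral over $N$ of the Chern--Simons form of $A(s)$ relative to $B$, wedged with $\vartheta$. This does not depend on the choice of a nearby $B$ or of the gauge. Indeed, two choices differ by a path of connections pulled back from $\Sigma$, along which $\cw\wedge\vartheta=0$, and by a gauge transformation close to the identity. Since $F_B\wedge\vartheta=0$, the linear term in $a$ vanishes, and \eqref{e:slice} gives $|\cs(s)|\le C\int_{\{s\}\times N}e(A)$.

By \eqref{e:phi} and \eqref{e:excess}, $e(A)\vol=\cw(A)\wedge\vartheta+O(e^{-\delta\tau})$. By Stokes' theorem on short intervals, the integral of $\cw(A)\wedge\vartheta$ between two levels is the difference of the values of $\cs$. So $G(s)=\Ex(s,2T-s)$ satisfies
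\[
G\le-CG'+Ce^{-\delta s},
\]
and hence decays exponentially. All covariant derivatives of $F$ are bounded, so by interpolation all covariant derivatives of $\Pi F$ are $O(e^{-\delta\tau})$. In temporal gauge, $\partial_sA=\partial_s\lrcorner F$ is a component of $\Pi F$. Integrate from $s=T$, and apply \eqref{e:slice} there. If $T=\infty$, integrate from infinity, where the limit has $\Pi F=0$.
\end{proof}

\subsection{\em No Charge Crosses the Neck}\hfill

\vspace{2mm}

Let $A_i\in\M_{T_i}$ with $T_i\to\infty$. By Lemma~\ref{l:energy}, we can choose $\sigma_i\in[T_i/2,T_i]$ with $\Ex_i(\sigma_i-1,\sigma_i+1)\to0$. Cutting at $s=\sigma_i$ divides $Y$ into pieces $Y^i_\pm\subset Y_\pm^{\le3T_i/2}$. The energy is $O(T_i)$. So by \eqref{e:phi}, the statements of Lemma~\ref{l:linear} hold after integration over $Y^i_\pm$, up to errors $O(T_ie^{-\delta T_i})$.

\begin{lem}\label{l:quantum}
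After passing to a subsequence, the limits
\[
x_\pm=\lim_{i\to\infty}\frac1{2\pi\ell}\int_{Y^i_\pm}\cw(A_i)\wedge\Rea\Omega_\pm
\]
exist. They are non-negative integer multiples of $\frac12\sqrt{n_\mp}$.
\end{lem}

\begin{proof}
We treat the $+$ half. Apply Lemma~\ref{l:good} with $j=2$ and a small $\epsilon$, and call $s\le3T_i/2$ good if it satisfies the hypotheses of that lemma. For good $s$, extend $A_i|_{Y_+^{\le s}}$ to a connection $A'$ on $Y_+$ that interpolates to $B$ over $[s,s+1]$ and equals $B$ afterwards. Integrating $\cw(A')$ over the $\alpha$-circle gives a closed compactly supported $3$-form on $V$. Let
\[
\mathfrak r_i(s)\in H^3_c(V;\R)=H^3(Z,S;\R)
\]
be its class.

\emph{The class is integral.} The bundle of $A'$ extends over $\widehat Z=(S^1\times Z)\cup_{S^1\times S}(\mathbb D^2\times S)$, where $\mathbb D^2$ is a disc. The projection $\widehat Z\to Z$ is an isomorphism on $H^2(\,\cdot\,;\Z/2)$, and $H^3(Z;\Z)$ is torsion-free. So the bundle lifts to $U(2)$, with $c_1$ pulled back from $Z$. The value of $\mathfrak r_i(s)$ on a relative $3$-cycle $\zeta$ is the value of $c_2-c_1^2/4$ on the $4$-cycle $(S^1\times\zeta)\cup(\mathbb D^2\times\partial\zeta)$. The class $c_1^2$ vanishes on this cycle, so the value is an integer.

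\emph{The class comes from $\Sigma$.} The class of $\cw(A')$ on $Y_+$ is $\kappa_0[u]$, which is pulled back from $V$. So $\mathfrak r_i(s)$ maps to zero in $H^3(V;\R)$. The map $H^3(Z)\to H^3(V)$ is injective because $H^1(S)=0$. As $H^3(Z;\Z)$ is torsion-free, $\mathfrak r_i(s)$ is the coboundary of some $\gamma\in H^2(S;\Z)$. Therefore
\begin{equation}\label{e:period}
\int_V\mathfrak r_i(s)\wedge\Omega=\pm2\pi\ell\,\gamma\cdot([\omega_2]+i[\omega_3]).
\end{equation}

\emph{The class is bounded.} Fix bounded closed forms $\xi$ representing a basis of $H^3(V;\R)$. Since $\cw(B)\wedge\xi=0$,
\begin{equation}\label{e:pair}
\int_V\mathfrak r_i(s)\wedge\xi=\int_{Y_+^{\le s}}\cw(A_i)\wedge\xi+O(\epsilon).
\end{equation}
For small $\epsilon$, integrality shows that $\mathfrak r_i(s)$ is independent of the choices and constant on intervals of good levels. By Lemma~\ref{l:energy}, the levels that are not good lie in a bounded number of intervals of bounded length, and the energy over these intervals is bounded. By \eqref{e:pair}, $\mathfrak r_i(s)$ is bounded independently of $i$ and $s$.

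Pass to a subsequence along which $\mathfrak r_i(\sigma_i)$ is constant, and let $\gamma$ be a corresponding class. At the level $\sigma_i$ the error in \eqref{e:pair} tends to zero. So $\int_{Y^i_+}\cw(A_i)\wedge\Omega$ converges to \eqref{e:period}. By Lemma~\ref{l:linear}(2), $\gamma\cdot[\omega_3]=0$, so $\gamma\in W$ by \eqref{e:W}. Finally, $W\cdot[\omega_2]=\frac12\sqrt{n_-}\,\Z$, and $x_+\geq0$ by Lemma~\ref{l:linear}(1).
\end{proof}

\begin{prop}\label{p:invariant}
We have $x_+=x_-=0$. Consequently $\partial_{\alpha_\pm}\lrcorner F_{A_i}\to0$ in $L^2$ on compact subsets of $Y_\pm$.
\end{prop}

\begin{proof}
Let $\eta_\pm$ be the forms of Proposition~\ref{p:schwarz}. The closed forms $\Rea\Omega_+$ on $Y^i_+$ and $d\alpha_-\wedge\eta_-$ on $Y^i_-$ both restrict to the cut as $d\beta\wedge\omega_2$ plus an exponentially small exact form. The form $\cw(A_i)-\kappa_0u$ is exact on $Y$ and bounded on the cut. By Stokes' theorem,
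\[
\int_{Y^i_+}(\cw(A_i)-\kappa_0u)\wedge\Rea\Omega_++\int_{Y^i_-}(\cw(A_i)-\kappa_0u)\wedge d\alpha_-\wedge\eta_-\longrightarrow0 .
\]
Here $u\wedge\Rea\Omega_+=0$, since both forms come from $V_+$. Divide by $2\pi\ell$ and apply Lemma~\ref{l:linear}(3) on $Y^i_-$. Since $\kappa_0\le2$, we find
\[
x_+-\tfrac14x_-\le\kappa_0\int_{V_-}u\wedge\eta_-<\tfrac34 .
\]
Likewise $x_--\frac14x_+<\frac34$. Hence $\max(x_+,x_-)<1$. But $\frac12\sqrt{n_\pm}\geq1$, so Lemma~\ref{l:quantum} forces $x_\pm=0$. The last claim follows from Lemma~\ref{l:linear}(1).
\end{proof}

\subsection{\em The Limits on the Halves}\hfill

\vspace{2mm}

We use the following theorem of Bando--Siu \cite[Theorem 2]{BS94}. A Hermitian holomorphic bundle with locally square integrable curvature, defined outside a closed set of locally finite Hausdorff measure of real codimension four, extends as a reflexive sheaf. If the metric is Hermitian--Einstein, it is smooth wherever the sheaf is locally free. The same holds for projectively Hermitian--Yang--Mills metrics with smooth trace curvature, by a local conformal change.

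\begin{lem}\label{l:extend}
Let $A$ be a Hermitian--Yang--Mills $SO(3)$-connection on the complement of a compact set of finite $\mathcal H^2$-measure in $V$, with locally square integrable curvature. Suppose that $A$ lifts to a $U(2)$-connection whose trace curvature is that of a smooth Hermitian metric on $\cO_Z(H)$, and that $A$ converges exponentially to $B\in M$. Then
\[
\lim_{R\to\infty}\int_{V^{\le R}}(\cw(A)-\kappa_0u)\wedge\omega\geq0 .
\]
If equality holds, then $A$ extends smoothly, and $A\cong A_\cF$ for the bundle $\cF\in\LL$ restricting to $B$.
\end{lem}

\begin{proof}
Twist the lift by a line bundle with connection pulled back from $\C$, so that its limiting holonomy around the $\beta$-circle is trivial. By Bando--Siu, it defines a reflexive sheaf $\cE$ on $V$. We extend $\cE$ over $S$.

Take holomorphic coordinates $(w,x_1,x_2)$ near a point of $S$, with $w=1/f$, and a smooth frame of the pull-back of the bundle of $B$. In this frame
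\[
\bar\partial_A=\bar\partial+p\,d\bar w+\textstyle\sum_jq_j\,d\bar x_j .
\]
For some $\epsilon>0$, the matrix $p$ and its $x$-derivatives are $O(|w|^{\epsilon-1})$. The $q_j$ converge as $w\to0$, with all $x$-derivatives, to the coefficients of $\bar\partial_B$. On a small disc, the Cauchy transform and the contraction principle solve $\partial_{\bar w}g=-pg$, with $g$ continuous, invertible and smooth in $x$. In the frame $g$ there is no $d\bar w$ term. By integrability, the other coefficients are holomorphic in $w\neq0$. They are bounded, so they extend smoothly over $w=0$.

We obtain local holomorphic frames that are continuous up to $S$. Their transition functions are bounded and therefore extend. This gives a reflexive sheaf $\cE$ on $Z$, locally free near $S$, with $\cE|_S$ the stable bundle of $B$. The metric extends continuously over $S$.

The limit in the statement equals $(\kappa(\cE)-\kappa_0u)\cdot k$. To see this, cut off $A$ to $B$ far along the end. There $\cw(B)-\kappa_0u$ is the differential of a $3$-form on $\Sigma$, and we subtract the differential of a cut-off of this form. Neither change affects the limit. Near each of the finitely many singular points of $\cE$, change $\omega$ by a bounded exact form supported in a ball of radius $r$, so that it vanishes near the point. This changes the integral by at most $C\int_{B_r}|F_A|^2$, which tends to zero with $r$. Chern--Weil theory now gives the identity.

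The inequality is thus Proposition~\ref{p:block}. In the case of equality $\cE=\pi^*\cF(aS)$ is locally free, so $A$ is smooth by Bando--Siu. It is $A_\cF$ by the uniqueness at the end of Section~\ref{s:bundles}.
\end{proof}

For $b\in\LL_+\cap\LL_-$, let $A_\pm(b)$ be the instantons on $Y_\pm$ given by the two bundles restricting to $b$.

\begin{thm}\label{t:limit}
Let $A_i\in\M_{T_i}$ with $T_i\to\infty$. After passing to a subsequence, there is $b\in\LL_+\cap\LL_-$ such that:
\begin{enumerate}
\item modulo gauge, $A_i\to A_\pm(b)$ smoothly on compact subsets of $Y_\pm$;
\item in a temporal gauge on $\{\tau\geq R\}$, for some fixed $R$, we have $|\nabla^j(A_i-B_i)|\le C_je^{-\delta\tau}$, where $B_i\in M$ and $B_i\to b$.
\end{enumerate}
\end{thm}

\begin{proof}
On each half, lift $A_i$ to a $U(2)$-connection inducing a fixed Chern connection on $\cO(H_\pm)$. By Lemma~\ref{l:energy} and \cite{N88,T00}, a subsequence converges smoothly modulo gauge to an instanton $A_\pm$ outside a closed set $\mathcal S_\pm\subset Y_\pm$ of locally finite $\mathcal H^3$-measure. The energy densities converge to $|F_{A_\pm}|^2+\mathfrak d_\pm$, where $\mathfrak d_\pm\geq0$ is a measure supported on $\mathcal S_\pm$.

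We may assume that the excess densities converge to finite measures on the two ends. Lemma~\ref{l:good} then shows that $\mathcal S_\pm$ is compact. Lemma~\ref{l:decay} shows that $A_\pm$ converges exponentially to some $B_\pm\in M$.

By Proposition~\ref{p:invariant}, $\partial_{\alpha_\pm}\lrcorner F_{A_\pm}=0$. So the restriction of $A_\pm$ to each slice $\{\alpha_\pm\}\times V_\pm$ is Hermitian--Yang--Mills. Almost every slice meets $\mathcal S_\pm$ in a set of finite $\mathcal H^2$-measure and carries locally finite energy. Lemma~\ref{l:extend} applies to these slices, and integration over the circle gives
\[
\mathcal R_\pm:=\lim_{R\to\infty}\int_{Y_\pm^{\le R}}(\cw(A_\pm)-\kappa_0u)\wedge\phi_\pm\geq0 .
\]

On the other hand, $\int_Y(\cw(A_i)-\kappa_0u)\wedge\phi_{T_i}=0$. By \eqref{e:phi}, \eqref{e:excess} and Lemma~\ref{l:energy}, the region $\{\tau\geq R\}$ contributes $\Ex_i(R,2T_i-R)+O(e^{-\delta R})$ to this integral. Letting $i\to\infty$ and then $R\to\infty$, we obtain
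\[
\mathcal R_++\mathcal R_-+\mathfrak d_+(Y_+)+\mathfrak d_-(Y_-)+\lim_{R\to\infty}\limsup_{i\to\infty}\Ex_i(R,2T_i-R)=0 .
\]
All five terms are non-negative, so all vanish.

Since $\mathcal R_\pm=0$, almost every slice of $A_\pm$ is isomorphic to $A_{\cF_\pm}$, where $\cF_\pm\in\LL_\pm$ restricts to $B_\pm$. In particular $|F_{A_\pm}|$ is essentially bounded. Since $\mathfrak d_\pm=0$, $\epsilon$-regularity applies at every point, and the convergence is smooth everywhere. The holonomy of $A_\pm$ around the $\alpha_\pm$-circle is an automorphism of $A_{\cF_\pm}$, hence trivial. So $A_\pm$ is the pull-back of $A_{\cF_\pm}$.

The vanishing of the last term allows us to apply Lemma~\ref{l:decay} to $A_i$ on the whole region $\{\tau\geq R\}$, for a fixed large $R$. This gives $B_i$, and we may assume that $B_i\to b\in M$. Restricting the estimate to the two ends shows that $B_+=b=B_-$.
\end{proof}

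\begin{proof}[Proof of Theorem~\ref{t:main}(1)]
The statement about sequences is Theorem~\ref{t:limit}. It implies, by contradiction, that there are $T_0$ and $C$ with $|F_A|\le C$ for all $T\geq T_0$ and $A\in\M_T$. Uhlenbeck's theorem and elliptic regularity then show that $\M_T$ is compact.
\end{proof}

\section{\large\bf Counting the Instantons}\label{s:count}

\subsection{\em Uniqueness of Gluing}\hfill

\vspace{2mm}

The deformation operator of a connection $A$ acts on pairs of a $0$-form and a $1$-form by
\[
L_A(\xi,a)=\big(d_A^*a,\ d_A\xi+\star(\star\phi\wedge d_Aa)\big).
\]
It is a self-adjoint twisted Dirac operator. We use two results of S\'a Earp--Walpuski \cite[Theorem 1.2 and \S\S3--4]{SW15}. Their vanishing hypothesis holds by Proposition~\ref{p:lag}.
\begin{enumerate}
\item[(i)] If $\LL_\pm$ meet transversely at $b$, then for large $T$ there is a regular instanton $A_{b,T}$ on $(Y,\phi_T)$. It is a perturbation, tending to zero as $T\to\infty$, of the connection obtained by cutting off $A_\pm(b)$ to $b$ in the middle of the neck.
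\item[(ii)] Bounded solutions of $L_{A_\pm(b)}\underline a=0$ on $Y_\pm$ have limits in $T_bM$. They inject into $H^1(Z_\pm,\End_0\pi^*\cF_\pm)$, in such a way that taking the limit corresponds to restriction to $S_\pm$.
\end{enumerate}
The Chern--Weil form of the cut-off connection in (i) represents $\kappa_0[u]$, so $A_{b,T}\in\M_T$. By (ii) and Proposition~\ref{p:lag}, a bounded solution on $Y_\pm$ is determined by its limit, and the limit lies in $T_b\LL_\pm$.

\begin{lem}\label{l:kernel}
Suppose that $\LL_\pm$ meet transversely at $b$. Let $\bar A_i$ be connections on $(Y,\phi_{T_i})$ that converge to $A_\pm(b)$ in $C^2$ on compact sets. Suppose that $\bar A_i=\bar B_i+O(e^{-\delta\tau})$ in $C^2$ on the neck, for connections $\bar B_i\to b$ on $\Sigma$ that need not be ASD. Then $L_{\bar A_i}$ is injective for large $i$.
\end{lem}

\begin{proof}
Otherwise take $\underline a_i\in\ker L_{\bar A_i}$ with supremum norm one. These are bounded in $C^1$. On the neck they satisfy
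\[
\partial_s\underline a_i=\mathsf D_i\underline a_i+O(e^{-\delta\tau}),
\]
where $\mathsf D_i$ is the self-adjoint Dirac operator on $N$ twisted by $\bar B_i$. Its square is the Laplacian of $\TT^2$ plus the square of the twisted Dirac operator of $\Sigma$. The operator $d_b^*\oplus d_b^+$ is surjective, and so is the corresponding operator for $\bar B_i$ when $i$ is large. Hence $\ker\mathsf D_i=\ker(d^*_{\bar B_i}\oplus d^+_{\bar B_i})$ has constant dimension and converges to $T_bM$, and $\mathsf D_i$ has a uniform spectral gap.

Expanding in eigenvectors gives $\underline a_i=v_i+O(e^{-\delta\tau})$, with $v_i\in\ker\mathsf D_i$. A subsequence therefore converges to bounded solutions $\underline a_\pm$ on $Y_\pm$ with a common limit $v$, and these solutions are not both zero. But $v\in T_b\LL_+\cap T_b\LL_-=0$, so $\underline a_\pm=0$, a contradiction.
\end{proof}

\begin{prop}\label{p:unique}
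Suppose that $\LL_\pm$ meet transversely at $b$, and that $A_i,A_i'\in\M_{T_i}$ both converge to $b$ in the sense of Theorem~\ref{t:limit}. Then $A_i\cong A_i'$ for large $i$.
\end{prop}

\begin{proof}
In the temporal gauges, the limits of the two sequences on an end differ by a gauge transformation that is independent of $s$ and fixes $b$. It is therefore the identity. So the gauges on the neck extend to identifications of the two bundles over $Y$, under which $A_i'-A_i\to0$ on compact subsets of $Y_\pm$.

After a small gauge transformation, $B_i'$ is in Coulomb gauge relative to $B_i$ on $\Sigma$. Extend $\tau$ by zero outside the neck, and let $\chi$ be a cut-off function equal to $1$ on $\{\tau\geq R+1\}$ and $0$ on $\{\tau\le R\}$. After decreasing $\delta$,
\[
a_i:=A_i'-A_i=\chi\,(B_i'-B_i)+a_i',
\]
where $a_i'\to0$ in the H\"older norms with weight $e^{\delta\tau}$. In particular, $d_{A_i}^*a_i\to0$ in these norms.

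The limiting connections are irreducible on both cores and on each unit piece of the neck. So $d_{A_i}^*d_{A_i}\geq c>0$ on $0$-forms, uniformly in $i$. Conjugating by a smoothing of $e^{\epsilon s}$ for small $|\epsilon|$ shows that the Green kernel decays at a uniform exponential rate. The operator thus has a uniformly bounded inverse in the weighted norms when $\delta$ is small. By the implicit function theorem, a gauge transformation that is small in these norms achieves $d_{A_i}^*a_i=0$.

Put $\bar A_i=A_i+\frac12a_i$. Then $d_{\bar A_i}a_i=F_{A_i'}-F_{A_i}$ and $d_{\bar A_i}^*a_i=d_{A_i}^*a_i$. So $L_{\bar A_i}(0,a_i)=0$. Lemma~\ref{l:kernel} applies with $\bar B_i=\frac12(B_i+B_i')$, and gives $a_i=0$ for large $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(2)]
The set $\LL_+\cap\LL_-$ is finite. For large $T$ the regular instantons $A_{b,T}$ are pairwise distinct, because their limits are. Suppose that $\M_{T_i}$ contains another point $A_i$ for a sequence $T_i\to\infty$. By Theorem~\ref{t:limit}, a subsequence converges to some $b$. A further subsequence of $A_{b,T_i}$ converges to $b$ in the same sense. Proposition~\ref{p:unique} gives $A_i\cong A_{b,T_i}$, a contradiction.
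\end{proof}

\subsection{\em Calculation of Examples}\hfill

\vspace{2mm}

\begin{proof}[Proof of Corollary~\ref{c:one}]
Here $n_+\in\{6,14,22\}$ and $n_-\in\{10,18\}$. So even matchings exist, $\kappa_0=\frac32$, and $M$ is a single point \cite[Theorem 6.1.6]{HL10}. By Proposition~\ref{p:lag} and Theorem~\ref{t:main}, it suffices to show that $\LL_\pm$ are non-empty.

Each of the six families carries a globally generated rank two bundle $\cF$ with $c_1=H$. It is the dual spinor bundle on $Q$, the dual tautological bundle on $V_5\subset\mathrm{Gr}(2,5)$, and the dual Mukai bundle \cite{BKM24} on $X_n$. The degree $c_2\cdot H$ is $1$, $2$ and $(n+6)/4$ respectively. In each case $\kappa(\cF)\cdot(-K_X)=\frac32$.

If $\cF|_S$ were unstable, it would have a non-zero map to $\cO_S$, because $\Pic S=\Z h$. By global generation this map would split, which contradicts $c_2(\cF|_S)\neq0$. So $\cF|_S$ is stable, and $\cF\in\LL$.
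\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:V4}]
Now $n_\pm=8$ and $\kappa_0=2$. The surface $S_\pm$ is the base locus of a net of quadrics. All of them have rank at least five, because $\Pic S_\pm=\Z h_\pm$. By Mukai \cite[Example 0.9]{Mu84}, $M$ is the double cover of the net branched along the discriminant sextic, and its points are the restrictions of the dual spinor bundles of the quadrics.

The smooth threefolds $X_\pm\supset S_\pm$ correspond to lines in the net that are transverse to the sextic. The spinor bundles of the quadrics on such a line are defined on $X_\pm$, so $\LL_\pm$ contains the preimage of the line. This preimage is an ample curve of genus two. Since $\LL_\pm$ is a smooth compact curve, it has no other component.

Both linear systems are base point free, so by Sard's theorem almost every pair $\LL_\pm$ is transverse. Theorem~\ref{t:main} applies to these pairs. Finally, let $b\in M$ lie on neither ramification curve. We can choose $\LL_\pm$ through $b$ with general complex tangent lines for the two complex structures. They then meet transversely at $b$, and this intersection point persists for all nearby pairs.
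\end{proof}

\end{document}
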